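# Sharp sample complexity for restricted isometries with structured measurements and redundant dictionaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krahmer, Needell and Ward proved that $O(\delta^{-2}s\eta^2\log^3(s\eta^2)\log N)$ samples from an incoherent orthonormal system give the restricted isometry property (RIP) for a Parseval frame with $N$ elements and localization factor $\eta$. We reduce this to $O(\delta^{-2}s\eta^2\log(2s\eta^2)\log(eN/s\eta^2))$ and prove a matching lower bound whenever $\eta\le s^{O(1)}$. For the ordinary RIP this determines the worst-case sample complexity jointly in sparsity, dimension, coherence, distortion and confidence. In particular it settles the dependence on the distortion, which Burstein, Iosevich and Krause left open. We also remove $\eta$ from the recovery guarantee, settle a conjecture on harmonic frames, and improve the RIP bound for Pauli measurements.

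## 1. Introduction

### 1.1 Setting

Throughout, $C,c>0$ are absolute constants whose values may change.

Let $(\Omega,\nu)$ be a probability space, and let the vectors $r_t\in\mathbb C^n$ satisfy $\int r_tr_t^*\,d\nu(t)=I$. The orthonormal systems of [KNW] are the case $\Omega=[n]$. Draw $t_1,\dots,t_m$ independently from $\nu$ and put
$$Au=m^{-1/2}(\langle u,r_{t_i}\rangle)_{i\le m}.$$

Let $D\in\mathbb C^{n\times N}$ be a Parseval frame ($DD^*=I$) with columns $d_j$. Let $\omega_j\ge1$ be weights with $|\langle d_j,r_t\rangle|\le\omega_j$ for all $t$. Write $\|x\|_{\omega,1}=\sum_j\omega_j|x_j|$ and $\|x\|_{\omega,0}=\sum_{x_j\ne0}\omega_j^2$.

The matrix $A$ has the *$D$-RIP with parameters $(s,\delta)$* if $|\|Au\|_2^2-1|\le\delta$ for every unit vector $u=Dz$ with $\|z\|_{\omega,0}\le s$. The *localization factor* $\eta$ is the supremum of $\|D^*u\|_{\omega,1}/\sqrt s$ over these $u$. For $\sigma=s\eta^2$, they all lie in
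$$T_\sigma=\{u\in\mathbb C^n:\ \|u\|_2\le1,\ \|D^*u\|_{\omega,1}\le\sqrt\sigma\}.$$

The *unweighted setting with coherence $K\ge1$* means that $|\langle d_j,r_t\rangle|\le K$, while sparsity and $\eta$ are defined with all weights equal to $1$.

### 1.2 Previous results

The main theorem of Krahmer, Needell and Ward [KNW, Theorem 3.1] gives the $D$-RIP with probability $1-\gamma$ when
$$m\ge C\delta^{-2}\sigma\max\{\log^3\sigma\,\log N,\ \log(1/\gamma)\},\qquad\sigma=s\eta^2 .$$
The best later results known to me are the following.

- **General systems.** Building on Haviv and Regev [HR], Brugiapaglia, Dirksen, Jung and Rauhut [BDJR, Theorem 1.1] treat arbitrary subsets of an $\ell_1$ ball. Applied to $T_\sigma$, their theorem gives the $D$-RIP with $C\delta^{-2}\sigma\log^2(2\sigma/\delta)\log(eN)$ samples.
- **Flat matrices.** For $D=I$ and square orthogonal transforms with unimodular entries, Burstein, Iosevich and Krause [BIK1] proved that $C\delta^{-5}s\log(2s/\delta)\log(2eN/s)$ rows suffice. They remark that $\delta^{-5}$ can be replaced by $\delta^{-2}\log(2/\delta)$, and state that the sharp dependence on $\delta$ remains open.
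- **Lower bounds.** Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] showed that the Walsh matrix needs $cs\log s\log(N/s)$ random rows when $\min(s,N/s)\ge\log^CN$; see also [Rao]. This bound does not grow as $\delta\to0$.

### 1.3 New results

Put $\omega_{\min}=\min_j\omega_j$ and
$$L_1=\log\Big(e+\frac{\sigma}{\omega_{\min}^2}\Big),\qquad L_2=\log\Big(e+\min\Big\{N,\frac{\|\omega\|_2^2}{\sigma}\Big\}\Big).$$

**Theorem 1.** *Let $\sigma>0$ and $\delta,\gamma\in(0,1)$. If*
$$m\ge C\delta^{-2}\sigma\,[L_1L_2+\log(1/\gamma)],\tag{1}$$
*then with probability at least $1-\gamma$,*
$$\sup_{u\in T_\sigma}\big|\|Au\|_2^2-\|u\|_2^2\big|\le\delta .$$
*In particular, (1) with $\sigma=s\eta^2$ gives the $D$-RIP with parameters $(s,\delta)$. In the unweighted setting with coherence $K$, the $D$-RIP holds with probability at least $1-\gamma$ if*
$$m\ge C\delta^{-2}K^2s\eta^2\Big[\log(2s\eta^2)\log\frac{eN}{s\eta^2}+\log\frac1\gamma\Big].\tag{2}$$

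This removes two logarithms from [KNW] and one from [BDJR], and no logarithm in (2) contains $\delta$ or $K$. For flat matrices it improves the theorem of [BIK1] by a factor $\delta^{-3}\log(2s/\delta)/\log(2s)$, and their remark by a factor $\log(2/\delta)\log(2s/\delta)/\log(2s)$.

**Theorem 2 (lower bound).** *Let $k\ge1$ and $a,q\ge0$ be integers, let $s=2^k$, and let $K=1$ or $K\ge\sqrt2$. There is an instance of the unweighted setting with $\Omega=[n]$, coherence $K$, $\eta^2\asymp2^q$ and $N\asymp2^{q+a}s$ that has the following property. If $\delta\le1/2$, $\gamma\le1/256$, and the $D$-RIP with parameters $(s,\delta)$ holds with probability at least $1-\gamma$, then*
$$m\ge c\,\delta^{-2}K^2s\eta^2\Big[\log(2s)\log\frac{eN}{s\eta^2}+\log\frac1\gamma\Big].$$
*For $q=0$ the frame is an orthonormal basis. If also $K=1$, the instance is the Walsh matrix.*

So (2) is optimal up to a constant whenever $\eta\le s^{O(1)}$. For $s\ge2$, the worst-case sample complexity of the ordinary RIP for bounded orthonormal systems has order
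$$\delta^{-2}K^2s\,[\log(2s)\log(eN/s)+\log(1/\gamma)].$$
When $\eta$ is superpolynomial in $s$, a gap between $\log(2s)$ and $\log(2s\eta^2)$ remains. I also do not claim optimality for each individual system, such as the cyclic Fourier matrix.

The recovery theorem [KNW, Theorem 1.2] asks for $CK^2s\eta^2\log^3(s\eta^2)\log N$ samples. There the localization factor can be removed entirely.

**Corollary 3.** *In the unweighted setting, let $D$ be any Parseval frame, let $1\le s\le N$, and suppose that*
$$m\ge CK^2s\,[\log(2s)\log(eN/s)+\log(1/\gamma)].$$
*With probability at least $1-\gamma$ the following holds for all $f,y$ with $\|Af-y\|_2\le\varepsilon$. Every minimizer $f^\sharp$ of $\|D^*u\|_1$ subject to $\|Au-y\|_2\le\varepsilon$ satisfies*
$$\|f^\sharp-f\|_2\le\max\Big\{2\sqrt2\,\varepsilon,\ \frac{\|D^*f-(D^*f)_s\|_1}{\sqrt s}\Big\},$$
*where $(x)_s$ is a best $s$-term approximation of $x$.*

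The main example in [KNW] is the harmonic frame $D_{tj}=N^{-1/2}e^{2\pi itj/N}$, sampled uniformly with $r_t=\sqrt n\,e_t$. Their bound on $\eta$ grows with $N-n$, and they conjecture that it can be made to depend only on the redundancy $N/n$. Corollary 3 gives the desired recovery guarantee at every redundancy. For $\eta$ and for the $D$-RIP the conjecture is false, but nonuniform sampling restores a near-linear bound.

**Theorem 4.**

*(a) For the harmonic frame with $N=2n$, one has $s\eta^2\ge c\min(s^2,n)$. Uniform sampling needs $m\ge c\min(s^2,n)$ to give the $D$-RIP with parameters $(s,1/2)$ with probability at least $1/2$.*

*(b) There is a random choice of $m\le C\delta^{-2}s\log(2s)\log^2(2n)$ points $t_i\in[n]$, with weights $w_i>0$, such that with probability at least $1-1/n$,*
$$\Big|\sum_iw_i|u(t_i)|^2-\sum_{t=1}^n|u(t)|^2\Big|\le\delta\sum_{t=1}^n|u(t)|^2$$
*for all $u(t)=\sum_{l=1}^sc_le^{i\theta_lt}$ with arbitrary real frequencies $\theta_l$. This gives the $D$-RIP for all harmonic frames at once.*

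The proof of Theorem 1 also works for matrices. It improves Liu's bound $C\delta^{-2}rd\log^6d$ for Pauli measurements [Liu].

**Corollary 5.** *Let $d$ be a power of two, let $1\le r\le d$, and let $W_1,\dots,W_m$ be independent uniform $d\times d$ Pauli matrices. Suppose that*
$$m\ge C\delta^{-2}rd\,[\log(2d)\log(2d/r)+\log(1/\gamma)].$$
*Then with probability at least $1-\gamma$, every $X$ of rank at most $r$ satisfies*
$$\Big|\frac dm\sum_i|\operatorname{tr}(W_iX)|^2-\|X\|_F^2\Big|\le\delta\|X\|_F^2 .$$

### 1.4 Method and credit

Representing coefficient vectors by probability measures, and charging all scales to one relative-entropy budget, are ideas found in [BIK1, BIK2]. Convexity plays a related role in [GMPT]. Chaining along the law of a maximizer goes back to Fernique; see [AAV] for an information-theoretic form.

The argument of [BIK1] rounds values to a grid that depends on $\delta$ and counts correction records. We instead partition the law of the maximizer by maximizing a penalized entropy. On each cell, every measurement is then subgaussian, with no union bound over the measurements. The conditional means form a martingale, and orthogonality of its increments leaves only one logarithm besides the entropy budget.

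## 2. An inequality for Gaussian sums of squares

Let $g$ be a standard Gaussian vector in $\mathbb R^m$. We use two classical results.

- **Sudakov's inequality** [LT]. A bounded set $T\subset\mathbb R^m$ with $\mathbb E\sup_{x\in T}\langle g,x\rangle\le w$ can be partitioned into at most $\exp(Cw^2/\epsilon^2)$ sets of diameter at most $\epsilon$.
- **Talagrand's transportation inequality** [Tal]. The vector $g$, conditioned on an event of probability $p>0$, can be coupled with a standard Gaussian vector $g'$ so that $\mathbb E\|g-g'\|_2^2\le2\log(1/p)$.

A *state* is a probability vector $P$ on a finite set $J$. An *observable* is a real function $h$ on $J$. Write $P(h)=\sum_jP(j)h(j)$ and $\|h\|=\max_j|h(j)|$, and let $\mathrm{KL}\ge0$ denote relative entropy. Fix a state $Q_0$ of full support. We need three standard facts.

**(E1)** If $Q=\sum_l\lambda_lP_l$ is a convex combination of states, then
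$$\sum_l\lambda_l\mathrm{KL}(P_l\|Q_0)=\mathrm{KL}(Q\|Q_0)+\sum_l\lambda_l\mathrm{KL}(P_l\|Q).$$

**(E2)** $P(h)\le \mathrm{KL}(P\|Q)+\log Q(e^h)$.

**(E3)** $\mathbb E\,Q_0(\exp\sum_ig_ih_i)\le\exp(\frac12\|\sum_ih_i^2\|)$.

For Corollary 5 only, we also need the *matrix setting*. There states are density matrices, observables are Hermitian matrices with the operator norm, and $Q_0$ is a multiple of the identity. One sets $P(h)=\operatorname{tr}(Ph)$ and $\mathrm{KL}(P\|Q)=\operatorname{tr}P(\log P-\log Q)$.

The three facts remain true. (E1) follows by expanding the definition. (E2) follows from its scalar case, since measuring in an eigenbasis of $h$ does not increase relative entropy [Lin]. (E3) follows from [Tro, Lemmas 3.4 and 4.3]. This section and Proposition 9 apply verbatim in both settings.

**Theorem 6.** *Let $\Gamma\ge1$ and $M,R>0$. Let $h_1,\dots,h_m$ be observables with $\|h_i\|\le1$ and $\|\sum_ih_i^2\|\le M$. Let $\mathcal P$ be a nonempty set of states, each satisfying $\mathrm{KL}(P\|Q_0)\le\Gamma$ and $\sum_iP(h_i)^2\le R^2$. Then*
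$$\mathbb E\sup_{P\in\mathcal P}\Big|\sum_ig_iP(h_i)^2\Big|\le CR\sqrt{\Gamma\ell},\qquad\ell=\log(e+M/R^2).$$

### 2.1 Reductions

By separability and monotone convergence, we may assume that $\mathcal P$ is finite. Put $X_P=\sum_ig_iP(h_i)^2$. For a fixed $P'\in\mathcal P$,
$$\sup_P|X_P|\le\sup_P(X_P-X_{P'})+\sup_P(X_{P'}-X_P)+|X_{P'}|.$$
Since $\mathbb E|X_{P'}|\le R$, symmetry gives $\mathbb E\sup|X_P|\le2\,\mathbb E\sup X_P+R$. It therefore suffices to bound $\mathbb E\sup X_P$.

We first record a bound for linear processes. Given $u\in\mathbb R^m$, apply (E2) with $Q=Q_0$ to $\lambda\sum_ig_iu_ih_i$. Use Jensen's inequality and (E3), and optimize over $\lambda>0$. This gives
$$\mathbb E\sup_{P\in\mathcal P}\sum_ig_iu_iP(h_i)\le\Big(2\Gamma\Big\|\sum_iu_i^2h_i^2\Big\|\Big)^{1/2}\le\sqrt{2\Gamma}\,\|u\|_2.\tag{3}$$

Let $P^*=P^*(g)$ maximize $X_P$, with ties broken in a fixed order. Let $\mu$ be its law, and discard the states of zero mass. For nonempty $B\subset\mathcal P$, let $\mathbb P_B$ and $\mathbb E_B$ denote conditioning on $P^*\in B$, and put $P_B=\mathbb E_BP^*$. Finally, write $F(P)=(P(h_i))_{i\le m}\in\mathbb R^m$.

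### 2.2 Regular partitions

Call $B$ *$\tau$-regular* if
$$\mathrm{KL}(P_E\|P_B)\le\tau\log\frac{e\,\mu(B)}{\mu(E)}\qquad\text{for every nonempty }E\subset B.$$
For a partition $\mathcal A$ of $\mathcal P$, put
$$H(\mathcal A)=\sum_{B\in\mathcal A}\mu(B)\log\frac1{\mu(B)},\qquad\Phi(\mathcal A)=\sum_{B\in\mathcal A}\mu(B)\,\mathrm{KL}(P_B\|Q_0).$$
By (E1), $\Phi$ does not decrease under refinement. Comparing with the partition into singletons gives $0\le\Phi\le\Gamma$.

**Lemma 7.** *Let $\tau_k=4^{-k}$. There are successively finer partitions $\mathcal A_0,\mathcal A_1,\dots$ of $\mathcal P$ such that:*

1. *every $B\in\mathcal A_k$ is $\tau_k$-regular;*
2. *every $B\in\mathcal A_k$ satisfies $(\operatorname{diam}F(B))^2\le M2^{-k}$;*
3. *the entropies $H_k=H(\mathcal A_k)$ satisfy $\sum_{k\ge0}\tau_kH_k\le C\Gamma$.*

*Proof.* The first inequality in (3), with all $u_i=1$, bounds the Gaussian width of $F(\mathcal P)$ by $\sqrt{2\Gamma M}$. Sudakov's inequality gives a partition $\mathcal S_k$ that has property 2 and satisfies $H(\mathcal S_k)\le C\Gamma2^k$.

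Let $\mathcal A_{-1}$ be the trivial partition. Given $\mathcal A_{k-1}$, let $\mathcal A_k'$ be its common refinement with $\mathcal S_k$. Choose $\mathcal A_k$ to maximize $\Phi-\tau_kH$ among the finitely many refinements of $\mathcal A_k'$. Property 2 is inherited from $\mathcal S_k$.

Let $E$ be a nonempty proper subset of $B\in\mathcal A_k$, and put $p=\mu(E)/\mu(B)$. By (E1), splitting $B$ into $E$ and $B\setminus E$ increases $\Phi$ by at least $\mu(E)\mathrm{KL}(P_E\|P_B)$. It increases $H$ by
$$\mu(B)\Big[p\log\frac1p+(1-p)\log\frac1{1-p}\Big]\le\mu(E)\log\frac ep .$$
Maximality of $\mathcal A_k$ now gives property 1.

Next compare $\mathcal A_k$ with the competitor $\mathcal A_k'$. Since $H(\mathcal A_k')\le H_{k-1}+C\Gamma2^k$ and $\Phi(\mathcal A_k')\ge\Phi(\mathcal A_{k-1})$,
$$\tau_k(H_k-H_{k-1})\le\Phi(\mathcal A_k)-\Phi(\mathcal A_{k-1})+C\Gamma2^{-k}.$$
The right side sums to at most $C\Gamma$. Property 3 follows because $\sum_k\tau_kH_k=\frac43\sum_k\tau_k(H_k-H_{k-1})$. ∎

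**Lemma 8.** *Let $B$ be $\tau$-regular with $0<\tau\le1$. Let $\|h\|\le1$ and $b=P_B(h^2)$. Given any partition of $B$, let $Z$ take the value $P_{B'}(h)-P_B(h)$ on each part $B'$. Then for every $y\ge1$,*
$$\mathbb E_BZ^2\le C\tau,\qquad\mathbb E_BZ^4\le C\tau\,(y\,\mathbb E_BZ^2+be^{-y}).$$

*Proof.* Let $t>0$, $E=\{Z\ge t\}$ and $p=\mathbb P_B(E)$. Suppose that $p>0$; then $t\le2$. Since $E$ is a union of parts, $P_E(h)-P_B(h)\ge t$.

For $\lambda>0$ put $\psi(\lambda)=e^\lambda-1-\lambda$. On $[-1,1]$ we have $e^{\lambda x}\le1+\lambda x+\psi(\lambda)x^2$, so
$$\log P_B(e^{\lambda h})\le\lambda P_B(h)+b\psi(\lambda).$$
By (E2) and regularity, $\lambda t\le\tau\log(e/p)+b\psi(\lambda)$. Equivalently,
$$p\le\exp\Big(1-\frac{\lambda t-b\psi(\lambda)}\tau\Big).\tag{4}$$
Take $\lambda=t/2\le1$, and use $\psi(\lambda)\le\lambda^2$ and $b\le1$. This gives
$$p\le e\cdot e^{-t^2/(4\tau)}.\tag{5}$$
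The same bounds hold for $-Z$. Integrating (5) proves the first claim.

We next show that
$$\mathbb P_B(|Z|\ge t)\le C\,\frac b\tau\,e^{-t^2/(8\tau)}\qquad\text{for }t\ge2\tau.\tag{6}$$
If $b\ge\tau$, this follows from (5). If $b=0$, let $\lambda\to\infty$ in (4). If $0<b<\tau$, take $\lambda=\log(\tau/b)$ in (4) to get $p\le e^2(b/\tau)^{t/\tau}\le e^2(b/\tau)^2$. The geometric mean of this bound and (5) gives (6).

Put $t_0=4\sqrt{\tau y}\ge2\tau$. Integrating (6) gives
$$\mathbb E_B[Z^4\mathbf 1_{|Z|\ge t_0}]\le Cb\tau y^2e^{-2y}\le Cb\tau e^{-y}.$$
The event $|Z|<t_0$ contributes at most $16\tau y\,\mathbb E_BZ^2$. ∎

### 2.3 Proof of Theorem 6

Write $F=F(P^*)$. Let $F_k=F(P_B)$, where $B$ is the cell of $\mathcal A_k$ containing $P^*$. Then $(F_k)_{k\ge0}$ is a martingale. Since $\mathcal P$ is finite, property 2 gives $F_k=F$ for large $k$. Set
$$F_{-1}=0,\qquad U_k=F_k-F_{k-1},\qquad a_k=\mathbb E\|U_k\|_2^2 .$$

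Orthogonality of the increments gives $\sum_ka_k=\mathbb E\|F\|_2^2\le R^2$. For $k\ge1$, both $F_k$ and $F_{k-1}$ lie in the convex hull of $F(B)$ for one cell $B\in\mathcal A_{k-1}$, so $a_k\le M2^{1-k}$.

Let $k_0=\lceil2\ell\rceil$. Since $M\le R^22^{k_0}$, we have $a_{k_0+j}\le2^{1-j}R^2$ for $j\ge1$. Splitting the sums at $k_0$ gives
$$\sum_k\sqrt{a_k}\le CR\sqrt\ell,\qquad\sum_k(\ell+k)a_k\le C\ell R^2.\tag{7}$$

Products of vectors below are coordinatewise. Telescoping $(F-F_{k-1})^2-(F-F_k)^2$ gives
$$\mathbb E\sup_PX_P=\mathbb E\langle g,F^2\rangle=\sum_k\mathbb E\langle g,U_k^2\rangle+2\sum_k\mathbb E\langle g,U_k(F-F_k)\rangle.\tag{8}$$

Fix $k$ and $B\in\mathcal A_k$. On the event $P^*\in B$, the vectors $U_k=u$ and $F_k=v$ are constant. Under $\mathbb P_B$, couple $g$ with a standard Gaussian $g'$ so that
$$\mathbb E_B\|g-g'\|_2^2\le2I_B,\qquad I_B=\log(1/\mu(B)).$$
The $\mu$-average of $I_B$ over $\mathcal A_k$ is $H_k$.

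**The first sum in (8).** Since $g'$ is centered,
$$\mathbb E_B\langle g,u^2\rangle=\mathbb E_B\langle g-g',u^2\rangle\le\sqrt{2I_B}\,\|u\|_4^2 .$$
Averaging over $B$ and using Cauchy–Schwarz gives $\mathbb E\langle g,U_k^2\rangle\le(2H_k\,\mathbb E\|U_k\|_4^4)^{1/2}$.

For $k\ge1$, apply Lemma 8 with $y=\ell+k$ to each $h_i$ on each cell of $\mathcal A_{k-1}$, partitioned by $\mathcal A_k$. Every state satisfies $\sum_iP(h_i^2)\le M$, and $Me^{-\ell}\le R^2$. Hence
$$\mathbb E\|U_k\|_4^4\le C\tau_k\big[(\ell+k)a_k+R^2e^{-k}\big].$$
This also holds for $k=0$, since $\|U_0\|_\infty\le1$. By Cauchy–Schwarz, Lemma 7 and (7),
$$\sum_k\mathbb E\langle g,U_k^2\rangle\le C\Big(\sum_k\tau_kH_k\Big)^{1/2}\Big(\sum_k\big[(\ell+k)a_k+R^2e^{-k}\big]\Big)^{1/2}\le CR\sqrt{\Gamma\ell}.$$

**The second sum in (8).** Since $g'$ is standard Gaussian and $uv$ is constant, (3) gives
$$\mathbb E_B\langle g',u(F-v)\rangle\le\mathbb E\sup_P\langle g',uF(P)\rangle\le\sqrt{2\Gamma}\,\|u\|_2 .$$
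Lemma 8, for the partition of $B$ into singletons, gives $\mathbb E_B\|u(F-v)\|_2^2\le C\tau_k\|u\|_2^2$. Therefore
$$\mathbb E_B\langle g-g',u(F-v)\rangle\le C\sqrt{\tau_kI_B}\,\|u\|_2 .$$
Add these two bounds and average over $B$. Since $\tau_kH_k\le C\Gamma$,
$$\mathbb E\langle g,U_k(F-F_k)\rangle\le C\big(\sqrt\Gamma+\sqrt{\tau_kH_k}\big)\sqrt{a_k}\le C\sqrt{\Gamma a_k}.$$
By (7), the sum over $k$ is at most $CR\sqrt{\Gamma\ell}$. ∎

## 3. The upper bounds

Consider a pointwise separable class of functions $\xi$ on $\Omega$ with $0\le\xi\le\sigma$ and $\mathbb E\xi\le1$. Put $\Delta=\sup_\xi|\frac1m\sum_i\xi(t_i)-\mathbb E\xi|$. Gaussian symmetrization [LT] gives
$$\mathbb E\Delta\le\frac Cm\,\mathbb E\sup_\xi\Big|\sum_ig_i\xi(t_i)\Big|.\tag{9}$$
Each $\xi$ has variance at most $\sigma$, so Bousquet's inequality [Bou] gives
$$\mathbb P(\Delta>2\,\mathbb E\Delta+x)\le\exp\big(-cm\min(x,x^2)/\sigma\big)\qquad(x>0).\tag{10}$$

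**Proposition 9.** *Let $(h_t)_{t\in\Omega}$ be observables with $\|h_t\|\le1$, and let $\Gamma\ge1$. Let $\mathcal P$ be a set of states, each satisfying $\mathrm{KL}(P\|Q_0)\le\Gamma$ and $\sigma\,\mathbb EP(h_t)^2\le1$. Suppose that $\delta,\gamma\in(0,1)$ and*
$$\frac\sigma m\,\mathbb E\Big\|\sum_ih_{t_i}^2\Big\|\le\kappa,\qquad m\ge C\delta^{-2}\sigma\,[\Gamma\log(e+\kappa)+\log(1/\gamma)].$$
*Then the class $\xi(t)=\sigma P(h_t)^2$, $P\in\mathcal P$, satisfies $\Delta\le\delta$ with probability at least $1-\gamma$.*

*Proof.* Conditionally on the sample, apply Theorem 6 with $M=\|\sum_ih_{t_i}^2\|$ and $R^2=m(1+\Delta)/\sigma$. The case $M=0$ is trivial. Note that $M/R^2\le\sigma M/m$. By (9), Cauchy–Schwarz and Jensen's inequality,
$$\mathbb E\Delta\le C\sqrt{\frac{\sigma\Gamma}m}\;\mathbb E\sqrt{(1+\Delta)\log(e+\sigma M/m)}\le C\sqrt{\frac{\sigma\Gamma\log(e+\kappa)}m}\,\sqrt{1+\mathbb E\Delta}.$$
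Hence $\mathbb E\Delta\le\delta/4$ if the constant in the hypothesis is large enough. Now apply (10) with $x=\delta/2$. ∎

**Proposition 10.** *Let $\phi_1,\dots,\phi_N:\Omega\to\mathbb C$ satisfy $|\phi_j|\le\omega_j$ and $\|\phi_j\|_{L_2(\nu)}\le1$. Under (1), with probability at least $1-\gamma$,*
$$\Big|\frac1m\sum_i|f(t_i)|^2-\|f\|_{L_2(\nu)}^2\Big|\le\delta$$
*for all $f=\sum_jx_j\phi_j$ with $\|f\|_{L_2(\nu)}\le1$, $\|x\|_{\omega,1}\le\sqrt\sigma$ and $\|x\|_2\le1$. The condition $\|x\|_2\le1$ may be dropped if the factor $L_2$ in (1) is replaced by $\log(e+N)$.*

*Proof.* Let $J=\{0\}\cup([N]\times\{\pm1,\pm i\})$ and set
$$P_x(j,\zeta)=\frac{\omega_j\,(\operatorname{Re}\bar\zeta x_j)_+}{\sqrt{2\sigma}}.$$
These masses sum to at most $1$; put the remaining mass at $0$. Let $h_t(0)=0$ and $h_t(j,\zeta)=\operatorname{Re}(\zeta\phi_j(t))/\omega_j$. Then $\|h_t\|\le1$ and
$$\operatorname{Re}f(t)=\sqrt{2\sigma}\,P_x(h_t).$$

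If $Q_0$ is uniform, then $\mathrm{KL}(P_x\|Q_0)\le\log(4N+1)$. If $\|x\|_2\le1$, we may instead take $Q_0(0)=1/2$ and $Q_0(j,\zeta)=\omega_j^2/(8\|\omega\|_2^2)$. Jensen's inequality then gives
$$\mathrm{KL}(P_x\|Q_0)\le\log\sum_J\frac{P_x^2}{Q_0}\le\log\Big(2+\frac{4\|\omega\|_2^2}\sigma\Big).$$
The better of these two choices allows $\Gamma=CL_2$.

The variables $Y_{ij}=|\phi_j(t_i)|^2/\omega_j^2$ lie in $[0,1]$ and have mean at most $\omega_{\min}^{-2}$. Thus $\mathbb Ee^{Y_{ij}}\le\exp(2\omega_{\min}^{-2})$, and
$$\mathbb E\Big\|\sum_ih_{t_i}^2\Big\|\le\mathbb E\max_j\sum_iY_{ij}\le\log N+\frac{2m}{\omega_{\min}^2}.$$
Since $N\le\|\omega\|_2^2/\omega_{\min}^2$, we have $\log N\le L_1+L_2$. By (1), this is at most $m/\sigma$.

So Proposition 9 applies with $2\sigma,\delta/2,\gamma/2$ in place of $\sigma,\delta,\gamma$, and with $\kappa=2+4\sigma/\omega_{\min}^2$, for which $\log(e+\kappa)\le CL_1$. This controls $(\operatorname{Re}f)^2$. Repeat the argument with $h_t(j,\zeta)=\operatorname{Im}(\zeta\phi_j(t))/\omega_j$ and add the two bounds. ∎

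**Proof of Theorem 1.** Take $\phi_j(t)=\langle d_j,r_t\rangle$, so that $\|\phi_j\|_{L_2(\nu)}=\|d_j\|_2\le1$. For $u\in T_\sigma$ put $x=D^*u$. Then $u=Dx$, so $f(t)=\langle u,r_t\rangle=\sum_jx_j\phi_j(t)$. Also $\|f\|_{L_2(\nu)}=\|x\|_2=\|u\|_2$. Proposition 10 gives the first claim.

For (2), take $\omega_j=K$ and $\sigma=K^2s\eta^2$, and note that $1\le s\eta^2\le N$. ∎

*Remark.* If $\nu$ is uniform on a finite set, Theorem 1 also holds for sampling without replacement, a model treated in [BIK1]. In Proposition 9, integrating (10) gives $\mathbb E(\Delta-3\delta/4)_+\le\gamma\delta/4$ for large $C$. The integrand is a convex function of the empirical measure. By Hoeffding's comparison theorem (see [GN]), its mean does not increase under sampling without replacement. Markov's inequality finishes the argument.

**Proof of Corollary 3.** We use the standard null-space argument (compare [KR]) in place of the $D$-RIP. Apply Theorem 1 with $\omega_j=K$, $\sigma=16K^2s$ and $\delta=1/2$. On the resulting event,
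$$\|D^*v\|_1\le4\sqrt s\,\|v\|_2\quad\Longrightarrow\quad\|v\|_2\le\sqrt2\,\|Av\|_2 .$$

Let $v=f^\sharp-f$, let $S$ be the support of $(D^*f)_s$, and put $\theta=\|(D^*f)_{S^c}\|_1$. From $\|D^*f^\sharp\|_1\le\|D^*f\|_1$ we get
$$\|D^*v\|_1\le2\|(D^*v)_S\|_1+2\theta\le2\sqrt s\,\|v\|_2+2\theta .$$
If $\|v\|_2\ge\theta/\sqrt s$, the implication above applies. Since $\|Av\|_2\le2\varepsilon$, it gives $\|v\|_2\le2\sqrt2\,\varepsilon$. ∎

**Proof of Corollary 5.** Normalize $\|X\|_F=1$ and write $X=X_1+iX_2$ with $X_1,X_2$ Hermitian. Both $|\operatorname{tr}(WX)|^2$ and $\|X\|_F^2$ split as sums over the two parts. After halving $\delta$, it therefore suffices to prove an additive error bound for Hermitian $X$ with $\|X\|_F\le1$ and nuclear norm $\|X\|_*\le\sqrt r$.

Let $X_\pm$ be the positive and negative parts of $X$. Set
$$Q_0=\frac{I_{2d}}{2d},\qquad P_X=\frac{X_+\oplus X_-}{\sqrt r}+\Big(1-\frac{\|X\|_*}{\sqrt r}\Big)Q_0,\qquad h_W=W\oplus(-W).$$
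Then $rd\,P_X(h_W)^2=d\,(\operatorname{tr}WX)^2$, which has mean $\|X\|_F^2\le1$. Moreover,
$$\mathrm{KL}(P_X\|Q_0)\le\log(2d\operatorname{tr}P_X^2)\le\log(2+4d/r).$$
Apply Proposition 9 with $\sigma=\kappa=rd$. ∎

## 4. Proof of Theorem 2

As in [BLLMR, Rao], the obstruction comes from indicators of subspaces. To capture $\delta$, we plant a small excess of mass on a random affine subspace and bound the second moment of the likelihood ratio.

**The instance.** Let $G=\mathbb F_2^q\times\mathbb F_2^a\times\mathbb F_2^k$, with points $(w,y,z)$. Let $\nu$ spread mass $K^{-2}$ uniformly on $G$. If $K>1$, put the remaining mass on one extra point $*$. Identify $\mathbb C^n$ with $L_2(\nu)$, so that the measurements are point evaluations; that is, $r_t=\nu(t)^{-1/2}e_t$.

Let $\chi$ range over the characters of $\mathbb F_2^{a+k}$, $\chi'$ over those of $\mathbb F_2^q$, and $w_0$ over $\mathbb F_2^q$. The frame consists of:

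- the functions $K\sqrt{1-2^{-q}}\,\chi'(w)\chi(y,z)$ on $G$, omitted if $q=0$;
- the functions $K\mathbf 1_{w=w_0}\chi(y,z)$ on $G$;
- the function $(1-K^{-2})^{-1/2}\mathbf 1_{\{*\}}$, if $K>1$.

The first two families are orthonormal bases of $L_2(G,\nu)$, scaled by $\sqrt{1-2^{-q}}$ and $2^{-q/2}$ respectively. So the frame is Parseval. All its elements are bounded by $K$.

Each element is orthogonal to all but at most $2^{q+1}$ elements. An $s$-sparse combination therefore has at most $2^{q+1}s$ nonzero frame coefficients, and $\eta^2\le2^{q+1}$.

For $\Lambda\in\mathbb F_2^{k\times a}$ and $b\in\mathbb F_2^k$, let
$$S=\{w=0,\ z=\Lambda y+b\},\qquad p=\nu(S)=(K^22^qs)^{-1}.$$
The expansion
$$\mathbf 1_S=s^{-1}\mathbf 1_{w=0}\sum_{\xi\in\mathbb F_2^k}(-1)^{\xi\cdot(z+\Lambda y+b)}$$
shows that $\mathbf 1_S$ is $s$-sparse in the frame. Every $s$-sparse function of unit norm is bounded by $K\sqrt s\,\eta$. Applying this to $p^{-1/2}\mathbf 1_S$ gives $\eta^2\ge2^q$.

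**Planting.** Define the probability density
$$\rho_S=1+\frac{2\delta}{1-1/s}\big(\mathbf 1_S-s^{-1}\mathbf 1_{w=0}\big).$$
It equals $1+2\delta$ on $S$. Let $\mathbb Q$ be the law of the sample obtained by choosing $(\Lambda,b)$ uniformly and then drawing $m$ independent points from $\rho_S\,d\nu$. Let $\mathbb P=\nu^{\otimes m}$, and let $E$ be the event that the $D$-RIP fails.

Given $S$, the number $Y$ of sample points in $S$ is binomial with mean $(1+2\delta)mp$. If $Y=0$ or $Y\ge\mathbb EY$, then $\mathbf 1_S$ violates the $D$-RIP. When $\mathbb EY\le1$, one of these always occurs. When $\mathbb EY>1$, a binomial variable satisfies $Y\ge\mathbb EY$ with probability greater than $1/4$ [GM]. Hence $\mathbb Q(E)\ge1/4$.

Let $S'$ be an independent copy of $S$. By Cauchy–Schwarz,
$$\frac1{16}\le\mathbb P(E)\,V\le\gamma V,\qquad V=\int\Big(\frac{d\mathbb Q}{d\mathbb P}\Big)^2d\mathbb P=\mathbb E_{S,S'}\Big(\int\rho_S\rho_{S'}\,d\nu\Big)^m.\tag{11}$$

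**The second moment.** Direct expansion gives
$$0\le\int\rho_S\rho_{S'}\,d\nu=1+\frac{4\delta^2}{(1-1/s)^2}\Big(\nu(S\cap S')-\frac ps\Big).$$
Suppose that $\Lambda-\Lambda'$ has rank $j$. Then $\nu(S\cap S')$ equals $p2^{-j}$ with probability $2^{j-k}$ over $b,b'$, and equals $0$ otherwise.

Put $\beta=16\delta^2pm$. The $m$-th power in (11) is at most $1$ if $j=k$ or $S\cap S'=\emptyset$. In all cases it is at most $\exp(\beta2^{-j})$. In particular, $V\le e^\beta$.

There are at most $4\cdot2^{j(k-j)}$ subspaces of dimension $j$ in $\mathbb F_2^k$. Each contains the range of $\Lambda-\Lambda'$ with probability $2^{-(k-j)a}$. So rank $j$ has probability at most $4\cdot2^{-(k-j)(a-j)}$, and
$$V\le1+4\sum_{j=0}^{\min(a,k-1)}2^{-(k-j)(a+1-j)}\exp(\beta2^{-j}).$$

Suppose that $\beta\le k(a+1)/7$. We have $x\le(j+1)(x-j)$ for $x\ge j+1$, and $(j+1)^22^{-j}\le9/4$. Therefore
$$\beta2^{-j}\le\tfrac9{28}(k-j)(a+1-j)\le\tfrac{\log2}2(k-j)(a+1-j).$$
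It follows that $V\le1+4\sum_{l\ge1}2^{-l/2}<11$. This contradicts (11), because $\gamma\le1/256$. Hence $\beta>k(a+1)/7$.

From (11) and $V\le e^\beta$ we also get $\beta\ge\log\frac1{16\gamma}\ge\frac12\log\frac1\gamma$. Thus
$$m\ge c\,\delta^{-2}p^{-1}\,[k(a+1)+\log(1/\gamma)].$$
The theorem follows, since $p^{-1}\asymp K^2s\eta^2$, $k\asymp\log(2s)$ and $a+1\asymp\log(eN/s\eta^2)$. ∎

## 5. Proof of Theorem 4

**(a)** Let $d=\lfloor(s-1)/8\rfloor$ and $b=2d+1\asymp s$. Let $\psi$ be the polynomial of degree $d$ defined by
$$\psi(\sin^2\theta)=\frac{\sin b\theta}{b\sin\theta}.$$
On $[0,1]$ we have $|\psi(x)|\le\min\{1,1/(b\sqrt x)\}$. Also $\psi(0)=1$, and $\psi(x)\ge2/\pi$ for $0\le x\le b^{-2}$.

Put $u(t)=\psi(\sin(\pi t/n))^4$ for $t\in[n]$. This is a combination of at most $8d+1\le s$ columns of $D$. With $j=\min(t,n-t)$ we have $2j/n\le\sin(\pi t/n)\le\pi j/n$. Summing the bounds on $\psi$ gives
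$$c(1+n/b^2)\le\|u\|_2^2\le\|u\|_1\le1+2n/b^2 .$$

Since $u=DD^*u$, we have $1=u(n)\le(2n)^{-1/2}\|D^*u\|_1$. Hence $s\eta^2\ge2n/\|u\|_2^2\ge c\min(s^2,n)$.

If the $D$-RIP with $\delta=1/2$ holds with probability at least $1/2$, then
$$\frac{\|u\|_2}{2\sqrt2}\le\mathbb E\|Au\|_2\le\mathbb E\|Au\|_1=\sqrt{\frac mn}\,\|u\|_1 .$$
This gives $m\ge cn/(1+n/b^2)\ge c\min(s^2,n)$.

**(b)** Let $\rho(t)=\min(t,n+1-t)$. For each $j\ge0$, cut the set $\{t:2^j\le\rho(t)<2^{j+1}\}$ into at most four intervals, each with at most $\max(1,2^{j-1})$ points. This partitions $[n]$ into $O(\log 2n)$ intervals $I$.

Put $I^+=\{t\in\mathbb Z:\operatorname{dist}(t,I)<|I|\}$. On $I^+$ we have $2^{j-1}<\rho<2^{j+2}$. So $I^+\subset[n]$, and each point lies in at most $12$ of the sets $I^+$.

We use a reproducing filter, in the manner of Juditsky and Nemirovski (see [OHJN]). Fix $I$ and put $\lambda=|I|$. Given $u$, let $\Pi$ be the orthogonal projection of $\mathbb C^\lambda$ onto the span of the $s$ vectors $(e^{i\theta_lb})_{b\in[\lambda]}$. Every length-$\lambda$ window of $u$ is fixed by $\Pi$, so
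$$u(t)=\sum_b\Pi_{ab}\,u(t-a+b)\qquad\text{for every }a\in[\lambda].$$
Averaging over $a$ gives $u=\varphi*u$, where $\varphi(l)=\lambda^{-1}\sum_{a-b=l}\Pi_{ab}$ is supported on $|l|<\lambda$. By Cauchy–Schwarz, $\|\varphi\|_2^2\le\|\Pi\|_F^2/\lambda\le s/\lambda$.

On $I$ we therefore have $u=\varphi*(u\mathbf 1_{I^+})$. This convolution is supported on an interval with fewer than $5\lambda$ points. Taking its discrete Fourier transform of length $5\lambda$, and using Cauchy–Schwarz and Parseval's identity, we obtain
$$u(t)=\sum_{l=1}^{5\lambda}x_le^{2\pi ilt/(5\lambda)}\quad(t\in I),\qquad\|x\|_1\le\sqrt{s/\lambda}\,\|u\mathbf 1_{I^+}\|_2 .$$

Draw $m_0=\lceil C\delta^{-2}s\log(2s)\log(2n)\rceil$ independent uniform points from $I$, and give each the weight $\lambda/m_0$. Apply the last assertion of Proposition 10 on $I$, with $\omega_l=1$ and $\sigma=s$, to the functions $\sqrt\lambda\,u/\|u\mathbf 1_{I^+}\|_2$. With probability at least $1-n^{-2}$, every $u$ satisfies
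$$\Big|\frac\lambda{m_0}\sum_{t_i\in I}|u(t_i)|^2-\|u\mathbf 1_I\|_2^2\Big|\le\frac\delta{12}\,\|u\mathbf 1_{I^+}\|_2^2 .$$
(If $u\mathbf 1_{I^+}=0$, this is trivial.) Take a union bound over the at most $n$ intervals, and sum over $I$. ∎
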